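\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}

\title[Kawasaki dynamics and the stochastic Cahn--Hilliard equation]{Critical fluctuations of the Ising--Kac model with Kawasaki dynamics in dimension three}
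\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional Ising model with a positive definite Kac interaction, evolving by Kawasaki dynamics near the critical temperature. We prove that the magnetization field converges to the renormalized stochastic Cahn--Hilliard equation, the conservative $\Phi^4_3$ dynamics, up to the explosion time of the latter. The initial profile is arbitrary, and the initial configuration is typical for the Gibbs measure conditioned on that profile. The proof traps the Dirichlet form of the spin system between those of two diffusions with the same limit. One step in the key bound resembles the replacement strategy of \cite{Zhao}: a quadratic term is spread out along a flow, and a functional inequality absorbs the remainder.
\end{abstract}

\maketitle

\section{Introduction}

The Ising--Kac model is a ferromagnet in which each spin interacts weakly with all spins within a large distance $\gamma^{-1}$. Under the Kawasaki dynamics, neighboring spins are exchanged, so the system is an exclusion process with a weak self-generated drift. Near the critical temperature its fluctuations are expected to be nonlinear. Giacomin, Lebowitz and Presutti \cite{GLP} conjectured that they are governed by the stochastic Cahn--Hilliard equation
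\begin{equation}\label{CH}
\partial_tX=\Delta\big(-\Delta X+\tfrac13X^3-AX\big)+\sqrt2\,\operatorname{div}\xi ,
\end{equation}
where $\xi$ is a vector-valued space-time white noise. The relevant scaling exists only for $d\le3$.

For the Glauber dynamics the analogous problem is solved. Convergence to the dynamical $\Phi^4_d$ model was proved in \cite{BPRS,FR} for $d=1$, by Mourrat and Weber \cite{MW} for $d=2$, and by Grazieschi, Matetski and Weber \cite{GMW} for $d=3$. These proofs start from a closed equation for the coarse-grained field. The Kawasaki dynamics has no such equation, because its current contains products of neighboring spins. Iberti \cite{Iberti} obtained partial results, and Wu \cite{Wu} derived \eqref{CH} in $d=1$ from a fluctuating hydrodynamic equation. Recently, Zhang \cite{Zhang} treated the one-dimensional spin system. Equation \eqref{CH} was solved in $d=2$ by R\"ockner, Yang and Zhu \cite{RYZ}, who proposed to approach the conjecture through Dirichlet forms. See also \cite{Ghafari} for a paracontrolled local theory of stochastic Cahn--Hilliard equations. We know of no derivation of \eqref{CH} from the spin system in dimension three.

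Our main result, Theorem \ref{thm main}, gives such a derivation. Dimension three is the most singular case. The solution has regularity below $-1/2$, and two divergent constants enter the critical temperature. We allow general exchange rates, including the heat bath and Metropolis rates. The restrictions on the kernel, the initial state and the time interval are collected in Remark \ref{rmk scope}.

One step of the proof has a parallel in Zhao's work \cite{Zhao} on occupation times of a reaction-diffusion model. There, inside a variational formula, a product of two neighboring occupation variables is spread out by the flow lemma of Jara and Menezes \cite{JM}. What is left is absorbed into the Dirichlet form by a logarithmic Sobolev inequality for a Bernoulli measure which is not invariant. We use the same flow in Lemma \ref{lem lower}, with a Poincar\'e inequality and with a Bernoulli measure whose profile is random. The profile is the Hubbard--Stratonovich field of the Ising--Kac measure.

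Errors in the drift are amplified by the singular nonlinearity, so we do not apply this estimate to the evolution equation. We apply it to the Dirichlet form, where a relative error $o(1)$ is harmless. The Kawasaki form turns out to lie between the forms of two Langevin diffusions for the auxiliary field. Both are driven by additive Gaussian noise, and both converge to \eqref{CH}. Conditioning on the Hubbard--Stratonovich field was used to prove functional inequalities in \cite{BB,BBD}, and is related to the two-scale method of \cite{GOVW}. The passage from forms to processes is in the spirit of Mosco convergence \cite{KS}. For the diffusions we adapt the paracontrolled analysis of $\Phi^4_3$ in \cite{GIP,CC,MW3,MWX}; see \cite{HX,FG} for related universality results without a conservation law.

Section \ref{sec model} defines the model and states the results, and Section \ref{sec prelim} collects some tools. Section \ref{sec langevin} treats Langevin approximations of \eqref{CH}. The Dirichlet forms are compared in Section \ref{sec compare}, and the proof is completed in Section \ref{sec proof}. Two computations are deferred to Appendix \ref{sec calc}.

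\section{Model and results}\label{sec model}

Let $\T_n=(\Z/n\Z)^3$ and $\T=\R^3/\Z^3$, and put
\[\gamma=n^{-1/4},\qquad \eps=\gamma^3,\qquad\text{so that}\qquad n^3=\eps^{-4},\quad \gamma n=\eps^{-1}.\]
Frequencies $k$ range over $2\pi\Z^3$, and we identify Fourier multipliers with their symbols. Let $J\ge0$ be a radial Schwartz function on $\R^3$ such that
\[\int J=1,\qquad \int|y|^2J(y)\,dy=6,\qquad \hat J\ge0 .\]
Examples are a Gaussian and, for a finite range, the convolution square of a radial bump function. Note that $c\min(|k|^2,1)\le1-\hat J(k)\le|k|^2$, and that $1-\hat J(k)\sim|k|^2$ as $k\to0$. The Hamiltonian is
\[H_n(\sigma)=-\frac12\sum_{x,y\in\T_n}J_n(x-y)\sigma_x\sigma_y,\qquad
J_n(x)=\gamma^3\sum_{z\in\Z^3}J(\gamma(x+nz))=\frac1{n^3}\sum_k\hat J(\eps k)e^{ik\cdot x/n}.\]
Fix a sequence $m_n\to m\in\R$ for which the state space
\[\Omega_n=\Big\{\sigma\in\{-1,1\}^{\T_n}:\ n^{-3}\sum_x\sigma_x=\eps m_n\Big\}\]
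is not empty. Let $\mu_n\propto e^{-\beta H_n}$ be the canonical Gibbs measure on $\Omega_n$.

For a nearest-neighbor bond $b=\{x,y\}$, let $\sigma^b$ be the configuration with $\sigma_x$ and $\sigma_y$ exchanged, and let $\nabla_bG(\sigma)=G(\sigma^b)-G(\sigma)$. The process $\sigma(t)$ has generator
\[L_nG=\frac{n^2}{\eps^2}\sum_bc_b\,\nabla_bG,\qquad c_b=\Phi(\beta\nabla_bH_n).\]
Here $\Phi>0$ is continuous, $\Phi(0)=1$ and $\Phi(s)=e^{-s}\Phi(-s)$, so that $\mu_n$ is reversible. We write $\E^n_\sigma$ for the expectation when the process starts from $\sigma$. The magnetization field is
\[X^n(\sigma)(y)=\frac1\eps\sum_{x\in\T_n}J_n(ny-x)\,\sigma_x,\quad y\in\T,\qquad X^n_t=X^n(\sigma(t)).\]

Fix $A\in\R$. Let $q_n(0)=0$ and $q_n(k)=\eps^2\hat J(\eps k)/(1-\hat J(\eps k))$ for $k\ne0$. We take
\begin{equation}\label{beta}
\beta=1+\eps^2(\mathfrak c_n-\mathfrak b_n+A),\qquad \mathfrak c_n=\sum_kq_n(k),\qquad
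\mathfrak b_n=\frac23\sum_{k_1+k_2+k_3=0}q_n(k_1)q_n(k_2)q_n(k_3).
\end{equation}
The constants $\mathfrak c_n$ and $\mathfrak b_n$ are of order $\eps^{-1}$ and $\log\eps^{-1}$ respectively. Since $\nabla_bH_n=O(\gamma)$, we have $c_b=1+o(1)$ uniformly.

\subsection{The limit equation}
Let $\cC^a$ be the closure of the smooth functions in the Besov space $B^a_{\infty,\infty}(\T)$, with norm $\|\cdot\|_a$. The supremum norm is denoted by $\|\cdot\|_\infty$. Fix $0<\kappa\le10^{-4}$ and put
\[\cB=\cC^{-1/2-\kappa},\qquad\|\cdot\|=\|\cdot\|_{-1/2-\kappa},\qquad D_R=\{f\in\cB:\|f\|<R\}.\]
The exit time of a path from $D_R$ is denoted by $\tau_R$.

Equation \eqref{CH} has the usual renormalized meaning. Let $0\le\chi\le1$ be smooth and radial, with $\chi(k)=1$ for $|k|\le1$ and $\chi(k)=0$ for $|k|\ge2$. Consider
\begin{equation}\label{mollified}
\partial_tu=\Delta\big(-\Delta u+\tfrac13u^3-(\sfc-\sfb+A)u\big)+\sqrt2\,\chi(\eps k)\operatorname{div}\xi ,\qquad u_0=X_0\in\cB,
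\end{equation}
with the divergent constants $\sfc,\sfb$ of \eqref{constants} below. By Proposition \ref{prop langevin}, the solutions converge to a continuous $\cB$-valued Markov process $X$, defined up to an explosion time $\zeta>0$. We call $X$ the solution of \eqref{CH}, and write $\E_{X_0}$ for its expectation.

\subsection{Results}
Call $B\subset\cB$ \emph{admissible} if it is bounded, open, and contains an element of mean $m$. Our initial states are the constrained equilibria
\[\mu_n^B=\mu_n(\,\cdot\mid X^n\in B).\]
The first result shows that they do not degenerate.

\begin{proposition}\label{prop static}
Let $B,B'$ be admissible. For large $n$, the probabilities $\mu_n(X^n\in B)$ and $\mu_n(X^n\in B')$ are positive, and their ratio is bounded. The laws of $X^n$ under $\mu_n^B$ are tight in $\cB$.
\end{proposition}

Fix $T>0$. A \emph{test functional} is a function of the form
\[\Psi(X)=\Psi_0(X)\,\psi\Big(\sup_{t\le T}\|X_t\|\Big),\]
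where $\Psi_0$ is bounded and continuous on the Skorokhod space $D([0,T],\cC^{-1})$, and $\psi$ is continuous with compact support in $[0,\infty)$. We set $\Psi(X)=0$ if $\zeta\le T$. Convergence against all test functionals expresses convergence in law up to explosion. If $\zeta>T$ almost surely, it implies convergence in law in $D([0,T],\cC^{-1})$.

\begin{theorem}\label{thm main}
Let $\beta$ be given by \eqref{beta}. For every admissible $B$ and every test functional $\Psi$,
\[\lim_{n\to\infty}\int\Big|\E^n_\sigma\big[\Psi(X^n_\cdot)\big]-\E_{X^n(\sigma)}\big[\Psi(X_\cdot)\big]\Big|\,\mu_n^B(d\sigma)=0 .\]
\end{theorem}

Every initial datum is reached by shrinking $B$.

\begin{corollary}\label{cor main}
Let $X_0\in\cB$ have mean $m$. There are balls $B_n$ centered at $X_0$, with radii tending to zero, and sets $\mathcal G_n\subset\{X^n\in B_n\}$ with $\mu_n^{B_n}(\mathcal G_n)\to1$, such that
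\[\lim_{n\to\infty}\E^n_{\sigma^n}[\Psi(X^n_\cdot)]=\E_{X_0}[\Psi(X_\cdot)]\]
for all sequences $\sigma^n\in\mathcal G_n$ and all test functionals $\Psi$.
\end{corollary}

\begin{remark}\label{rmk scope}
The condition $\hat J\ge0$ is needed to construct the auxiliary field. The theorem concerns configurations which are typical for $\mu_n^B$, and says nothing about independent initial spins. We do not address whether $\zeta=\infty$, or whether $X^n$ is tight under the unconditioned measure $\mu_n$.
\end{remark}

\section{Preliminaries}\label{sec prelim}

Constants implied by $\lesssim$ and $O(\cdot)$ do not depend on $n$, but may depend on fixed parameters such as $R$ and $T$. We write $O(n^{-\infty})$ for a quantity smaller than every negative power of $n$. For $f:\T_n\to\R$ and a bond $b=\{x,y\}$, with a fixed orientation, let $\partial_bf=f(x)-f(y)$.

\subsection{Flow lemma}
Let $\ell=\lfloor n/4\rfloor$. The flow lemma of \cite{JM}, recalled in \cite[Section 3.3]{Zhao}, provides a flow on the bonds of $\{0,\dots,2\ell-2\}^3$ from $\delta_0$ to a probability measure bounded by $\ell^{-3}$. In dimension three, the sum of the squares of the flow is bounded uniformly in $\ell$. If the cube is translated by $x+e_i$, it avoids $x$. Summation by parts and the Cauchy--Schwarz inequality then give the following bound.

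\begin{lemma}\label{lem flow}
For $x\in\T_n$, $f:\T_n\setminus\{x\}\to\R$ and $1\le i\le3$,
\[f(x+e_i)^2\lesssim\sum_{b\not\ni x}(\partial_bf)^2+n^{-3}\sum_{z\ne x}f(z)^2 .\]
\end{lemma}

\subsection{Conditioned Bernoulli measures}\label{subsec bern}
For $\varphi:\T_n\to[-1,1]$, let $\nu_\varphi$ be the probability measure on $\Omega_n$ proportional to $\exp\sum_x\varphi_x\sigma_x$, with expectation $E_\varphi$. Define $a=a(\varphi)$ and $\rho_x$ by
\[\rho_x=\tanh(\varphi_x+a),\qquad n^{-3}\sum_x\rho_x=\eps m_n .\]
Then $\nu_\varphi$ is the product measure with means $\rho_x$, conditioned on $\Omega_n$. By the local central limit theorem, the conditioning event has probability of order $n^{-3/2}$. Put
\[\omega_x=\frac{\sigma_x-\rho_x}{1-\rho_x^2}=\frac{\sigma_x}{1+\sigma_x\rho_x},\qquad\omega_S=\prod_{x\in S}\omega_x,\qquad \mathcal D_\varphi(G)=\sum_bE_\varphi[(\nabla_bG)^2].\]

\begin{lemma}\label{lem bern}
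The following bounds hold uniformly in $\varphi$ and $G:\Omega_n\to\R$.
\begin{itemize}
\item[(i)] $\operatorname{Var}_\varphi(G)\lesssim n^2\mathcal D_\varphi(G)$.
\item[(ii)] $E_\varphi[\sigma_x]=\rho_x+O(n^{-3})$, and $E_\varphi[\sigma_x\sigma_y]=\rho_x\rho_y+O(n^{-3})$ for $x\ne y$.
\item[(iii)] $\sum_{|S|\le3}E_\varphi[G\omega_S]^2\lesssim E_\varphi[G^2]$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is the spectral gap estimate for the Kawasaki dynamics in a cube with a bounded external field, which is uniform in the field and in the number of particles. It is due to Quastel and Yau and to Caputo; see \cite{Caputo,Quastel}.

(ii) Let $p_x=\nu_\varphi(\sigma_x=1)$. Exchanging two spins gives
\[e^{-2\varphi_x}\nu_\varphi(\sigma_x=1,\sigma_y=-1)=e^{-2\varphi_y}\nu_\varphi(\sigma_x=-1,\sigma_y=1).\]
Distinct spins are negatively correlated, by Newton's inequalities for elementary symmetric polynomials. Since their sum is constant, $\sum_{y\ne x}|\operatorname{Cov}_\varphi(\sigma_x,\sigma_y)|\le1$. Averaging over $y$, we get
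\[p_xe^{-2\varphi_x}\,n^{-3}\sum_y(1-p_y)=(1-p_x)\,n^{-3}\sum_yp_ye^{-2\varphi_y}+O(n^{-3}).\]
Both averages are of order one. Hence $E_\varphi[\sigma_x]=\tanh(\varphi_x+a')+O(n^{-3})$ for a bounded number $a'$ independent of $x$. Summing over $x$ shows that $a'=a+O(n^{-3})$. Conditioning on $\sigma_y$ gives a measure of the same type on the other sites, with $a$ changed by $O(n^{-3})$. This proves the second formula.

(iii) By duality it suffices to show that $E_\varphi[(\sum_{|S|\le3}\alpha_S\omega_S)^2]\lesssim\sum\alpha_S^2$. Divide $\T_n$ into four parts of nearly equal size. Each $S$ misses one of them, so we may assume that all $S$ miss the same part. By the local central limit theorem, the law of the spins outside that part has a bounded density with respect to the product measure. Under the product measure the $\omega_S$ are orthogonal and bounded.
\end{proof}

\subsection{Paraproducts}
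Let $\Delta_j$ be the Littlewood--Paley blocks, let $S_j=\sum_{i<j-1}\Delta_i$, and write
\[fg=f\prec g+f\circ g+f\succ g,\qquad f\prec g=g\succ f=\sum_jS_jf\,\Delta_jg .\]
We use the following estimates from \cite{BCD,GIP}:
\begin{gather*}
\|f\prec g\|_{a'}\lesssim\|f\|_\infty\|g\|_{a'},\qquad \|f\prec g\|_{a+a'}\lesssim\|f\|_a\|g\|_{a'}\quad(a<0),\\
\|f\circ g\|_{a+a'}\lesssim\|f\|_a\|g\|_{a'}\quad(a+a'>0).
\end{gather*}
The commutator $\operatorname{com}(f,g,h)=(f\prec g)\circ h-f(g\circ h)$ is bounded from $\cC^a\times\cC^{a'}\times\cC^{a''}$ to $\cC^{a+a'+a''}$ if $0<a<1$ and $a'+a''<0<a+a'+a''$. Finally, suppose that a symbol $M$ satisfies $|\partial^\alpha M|\le2^{-j|\alpha|}$ for $|\alpha|\le6$ on the support of $\Delta_j$. Then the kernel of $\Delta_jM$, multiplied by $1+2^j|y|$, has a bounded $L^1$ norm.

\section{Langevin approximations}\label{sec langevin}

In this section we show that a whole class of diffusions converges to \eqref{CH}. We fix
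\[\delta=1/100,\qquad\theta=3/20,\qquad\Lambda=\eps^{-1-\kappa}.\]

A \emph{scheme} is a sequence, indexed by $n$, of even nonnegative multipliers $\lambda,q,\tilde q$ which vanish at $k=0$ and have the following properties. They are smooth on $\{|k|\ge1\}$, where for every $\alpha$
\begin{equation}\label{symbol}
|k|^{4-20\kappa}\lesssim\lambda\lesssim|k|^4,\qquad|\partial^\alpha\lambda|\lesssim\lambda|k|^{-|\alpha|},\qquad|\partial^\alpha q|+|\partial^\alpha\tilde q|\lesssim|k|^{-2-|\alpha|}.
\end{equation}
Moreover $q(k)=0$ for $|k|>2\Lambda$, and $\lambda\to|k|^4$ and $q,\tilde q\to|k|^{-2}$ pointwise. Put
\begin{equation}\label{constants}
\sfc=\sum_kq(k),\qquad\sfb=2\sum_{l_1,l_2}q(l_1)q(l_2)\frac{(\lambda\tilde q)(l_1+l_2)}{\lambda(l_1+l_2)+\lambda(l_1)+\lambda(l_2)} .
\end{equation}
Let $W$ be a two-sided cylindrical Wiener process on $L^2(\T)$. We study
\begin{equation}\label{scheme}
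du=-\lambda\Big[u+\tilde q\big(\tfrac13u^3-(\sfc-\sfb+A)u+r(u)\big)\Big]dt+\sqrt{2\lambda q}\,dW .
\end{equation}
Equation \eqref{mollified} corresponds to $\lambda=|k|^4$, $\tilde q=|k|^{-2}$, $q=\chi(\eps k)^2|k|^{-2}$ and $r=0$.

Let $Z$ be the stationary mean zero solution of $dZ=-\lambda Z\,dt+\sqrt{2\lambda q}\,dW$. A nonzero remainder $r$ will occur only when \eqref{scheme} is an equation in a finite-dimensional affine space of trigonometric polynomials. We call $r$ \emph{negligible} if, for all $R$ and $T$, there are random variables $o_n\to0$ in probability such that
\begin{equation}\label{negligible}
\|r(u)\|_{-1/2-\delta}\le o_n\big(1+\|u-Z_t\|_\delta^2\big)
\end{equation}
for all $t\le T$ and all $u\in D_R$ in that space.

\begin{proposition}\label{prop langevin}
There is a continuous $\cB$-valued Markov process $X$, defined up to a time $\zeta>0$ and with $\|X_t\|\to\infty$ as $t\uparrow\zeta<\infty$, such that the following holds for every scheme with a negligible remainder.
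\begin{itemize}
\item[(a)] If $u_0\to X_0$ in $\cB$, then $\sup_{t\le T\wedge\tau_R(X)}\|u_t-X_t\|\to0$ in probability for all $R,T$. The process $X$ depends continuously on $X_0$ in the same sense.
\item[(b)] For every $R$ there are $t,R'>0$ such that $\P_{u_0}(\tau_{R'}>t)\ge3/4$ for large $n$ and all $u_0\in D_R$.
\item[(c)] For all $R,t,\eta>0$ there is a bounded set $\cK\subset\cC^{-1/2-\kappa/2}$ such that $\P_{u_0}(\tau_R>t,\ u_t\notin\cK)\le\eta$ for large $n$ and all $u_0$.
\item[(d)] Let $B$ be admissible, $R>0$ and $m_n'\to m$. There are $t,c>0$ such that $\P_{u_0}(u_t\in B)\ge c$ for large $n$ and all $u_0\in D_R$ of mean $m_n'$.
\end{itemize}
\end{proposition}

\subsection{The Gaussian terms}
Let $P_t=e^{-t\lambda}$ and $\Gamma_t=\lambda\tilde qP_t$, and define
\[If(t)=\int_0^t\Gamma_{t-s}f_s\,ds,\qquad\bar If(t)=\int_{-\infty}^t\Gamma_{t-s}f_s\,ds .\]
Let $\mathsf H_i$ be the monic Hermite polynomials with variance $\sfc$, and let $Z^{(i)}=\mathsf H_i(Z)$. Put
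\[Y=\tfrac13\bar IZ^{(3)},\quad U=\bar IZ^{(2)},\quad\Theta_1=Y\circ Z,\quad\Theta_2=U\circ Z^{(2)}-\sfb,\quad\Theta_3=Y\circ Z^{(2)}-\sfb Z .\]
We refer to $(Z,Z^{(2)},Y,U,\Theta_1,\Theta_2,\Theta_3)$ as the \emph{data}. The next lemma is proved in Appendix \ref{subsec gauss}.

\begin{lemma}\label{lem gauss}
The data converge in probability in $C([0,T],\cC^{a-\kappa/2})$, with $a=-\frac12,-1,\frac12,1,0,0,-\frac12$ respectively, and $Y$ also converges in $C^\delta([0,T],L^\infty)$. The limits do not depend on the scheme. For $2\le i\le5$, the variables $\Lambda^{1-i/2-\kappa}\sup_{t\le T}\|Z^{(i)}_t\|_{-1-\kappa}$ are bounded in probability.
\end{lemma}

\subsection{The fixed point}
Write $u=Z+w$ and $w=v-Y$. Then \eqref{scheme} becomes
\[v=z-I\big[Z^{(2)}w+Zw^2+\tfrac13w^3+(\sfb-A)(Z+w)+r\big],\qquad z_t=P_t(u_0-Z_0+Y_0).\]
Introduce $v^\sharp=v+I[w\prec Z^{(2)}]$ and $\mathcal Mw=I[w\prec Z^{(2)}]-w\prec U$. Substituting $w=v^\sharp-Y-w\prec U-\mathcal Mw$ in $w\circ Z^{(2)}$, we obtain the system
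\begin{equation}\label{system}
v^\sharp=z-I[\mathcal F+r],\qquad v=z-I[\mathcal F+r]-I[w\prec Z^{(2)}],
\end{equation}
where
\begin{align*}
\mathcal F={}&w\succ Z^{(2)}+(v^\sharp-\mathcal Mw)\circ Z^{(2)}-\operatorname{com}(w,U,Z^{(2)})-w\Theta_2-\Theta_3\\
&+Zv^2-2(ZY)v+ZY^2+\tfrac13w^3-A(Z+w).
\end{align*}
The products $ZY$ and $ZY^2$ are continuous functions of the data with values in $\cB$. Indeed, their resonant parts are $\Theta_1$ and $2Y\Theta_1+2\operatorname{com}(Y,Y,Z)+(Y\circ Y)\circ Z$. Thus \eqref{system} also makes sense for the limiting data. We solve it in the norm
\[\tn{v,v^\sharp}_{t_0}=\sup_{0<s<t\le t_0}\Big\{t^\theta\|v_t\|_\delta+t^{2\theta}\|v_t\|_{1/2+\delta}+t^{3\theta}\|v^\sharp_t\|_{1+\delta}+s^\theta\frac{\|v_t-v_s\|_\infty}{(t-s)^{\delta/4}}\Big\}.\]
For forcing terms we use $[f]_{t_0}=\sup_{t\le t_0}t^{3\theta}\|f_t\|_{-1/2-\delta}$.

\begin{lemma}\label{lem fixed}
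Suppose that the data are bounded by $L$ in the norms of Lemma \ref{lem gauss}, and let $t_0$ be small enough, depending only on $L$. Let $z,r$ be any functions with $\tn{z,z}_{t_0}\le1/2$ and $[r]_{t_0}\le1$. Then \eqref{system} has a unique solution in the unit ball, and
\[\tn{v,v^\sharp}_{t_0}\le3/4,\qquad\sup_{t\le t_0}\|v_t-z_t\|\le C(L)\,t_0^{1/25}.\]
If, as $n\to\infty$, the data and $z$ converge and $[r]_{t_0}\to0$, then the solution converges to that of the limiting system, and $v-z$ converges in $C([0,t_0],\cB)$.
\end{lemma}

\begin{proof}
Let $\lambda_j=2^{(4-20\kappa)j}$. By \eqref{symbol}, the kernel $\Gamma_{t,j}$ of $\Delta_j\Gamma_t$ satisfies
\begin{equation}\label{kernel}
\big\|(1+2^j|y|)\Gamma_{t,j}\big\|_{L^1}\lesssim2^{(2+\kappa)j}e^{-ct\lambda_j}.
\end{equation}
This holds even with $2$ in place of $2+\kappa$, and with a larger $c$. Each block contains finitely many frequencies, so $\Gamma$ converges, as $n\to\infty$, in the norm defined by \eqref{kernel}. For $t\le1$ and $a'\ge a$, we get from \eqref{kernel} and the analogous bounds on $P_t$ that
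\begin{equation}\label{smoothing}
\|\Gamma_tf\|_{a'}\lesssim t^{-\frac{2+\kappa+a'-a}{4-20\kappa}}\|f\|_a,\quad
\|P_tf\|_{a'}\lesssim t^{-\frac{a'-a}{4-20\kappa}}\|f\|_a,\quad
\|(P_t-1)f\|_\infty\lesssim t^{\delta/4}\|f\|_\delta .
\end{equation}

Let $(v,v^\sharp)$ lie in the unit ball. We first estimate $\mathcal Mw$. Since $U=IZ^{(2)}+P_\cdot U_0$,
\[\mathcal Mw(t)=-w_t\prec P_tU_0+\sum_j\int_0^t\Big\{\Gamma_{t-s}\big(S_jw_s\,\Delta_jZ^{(2)}_s\big)-S_jw_t\,\Gamma_{t-s}\Delta_jZ^{(2)}_s\Big\}ds .\]
The first term is $O(t^{-2\theta})$ in $\cC^{1+\delta}$. The $j$-th integral has frequencies of order $2^j$. By \eqref{kernel} and the regularity of $w$ in space and time, it is bounded by a constant times
\[2^{(3+2\kappa)j}\int_0^te^{-c'(t-s)\lambda_j}s^{-\theta}\big(2^{-\delta j}+(t-s)^{\delta/4}\big)ds\lesssim t^{-\theta}2^{(3+2\kappa)j}\lambda_j^{-1-\delta/4}\lesssim t^{-\theta}2^{-(1+\delta/2)j}.\]
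Hence $\|\mathcal Mw(t)\|_{1+\delta/2}\lesssim t^{-2\theta}$. We also have
\[\|w_t\|_\delta\lesssim t^{-\theta},\qquad\|w_t\|_{1/2-\kappa}\lesssim t^{-2\theta},\qquad\|v_t^2\|_{1/2+\delta}\lesssim t^{-3\theta}.\]
The paraproduct estimates now apply to every term of $\mathcal F$, and give $[\mathcal F]_{t_0}\le C(L)$.

By \eqref{smoothing}, $\Gamma_t$ maps $\cC^{-1/2-\delta}$ into $\cB$, $\cC^\delta$, $\cC^{1/2+\delta}$ and $\cC^{1+\delta}$ with norms $O(t^{-0.51})$, $O(t^{-0.64})$, $O(t^{-0.76})$ and $O(t^{-0.89})$. We integrate these against $s^{-3\theta}=s^{-0.45}$. For time increments we use the last bound in \eqref{smoothing}, together with
\[\int_s^t(t-s')^{-0.64}(s')^{-0.45}ds'\lesssim s^{-\theta}(t-s)^{0.06}.\]
The result is
\[\tn{If,If}_{t_0}+\sup_{t\le t_0}\|If(t)\|\lesssim t_0^{1/25}[f]_{t_0}.\]
Next, $\|w_t\prec Z^{(2)}_t\|_{-1-\kappa}\lesssim t^{-\theta}$, and $\Gamma_t$ maps $\cC^{-1-\kappa}$ into $\cB$, $\cC^\delta$ and $\cC^{1/2+\delta}$ with norms $O(t^{-0.64})$, $O(t^{-0.76})$ and $O(t^{-0.89})$. So the contribution of $I[w\prec Z^{(2)}]$ to $v$ is also $O(t_0^{1/25})$.

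All these bounds are multilinear in $(v,v^\sharp)$, the data, $\Gamma$ and $P_\cdot U_0$. The right-hand side of \eqref{system} is therefore a contraction of the unit ball for small $t_0$, and its fixed point depends continuously on these inputs. Finally, $t^\theta P_tU_0$ converges in $\cC^{1+\delta}$, uniformly in $t\le1$, by \eqref{smoothing} and the density of trigonometric polynomials.
\end{proof}

\subsection{Proof of Proposition \ref{prop langevin}}
For $z_t=P_tv_0$, \eqref{smoothing} gives $\tn{z,z}_{t_0}\lesssim t_0^{1/50}\|v_0\|$ and $\|z_t\|\lesssim\|v_0\|$. If $v_0$ converges in $\cB$, then $z$ converges in both norms, again by density. Thus Lemma \ref{lem fixed} applies for a time which depends only on $L$ and on a bound for $\|u_0\|$. We define $X$ by solving the limiting system with $r=0$ and restarting. This can be continued as long as $\|X_t\|$ does not tend to infinity.

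A negligible remainder is handled by continuity in time. As long as $\tn{v,v^\sharp}_t\le1$ and $\|u\|$ stays below a large constant $R'$, \eqref{negligible} gives $[r]_t\le C(L)o_n$. When this is at most one, Lemma \ref{lem fixed} improves both bounds. They therefore hold up to time $t_0$.

Choosing $L$ large, we obtain (b). Part (a) follows from Lemmas \ref{lem gauss} and \ref{lem fixed} after finitely many restarts. By (a), $X$ inherits from \eqref{mollified} the flow property, and depends only on $X_0$ and on the increments of $W$ after time zero. Hence it is Markov. For (c), restart at time $t-t_0$ with $t_0\le t$ small. This bounds $\|v_t\|_\delta$, while $Z_t-Y_t$ is bounded in probability in $\cC^{-1/2-\kappa/2}$.

It remains to prove (d). By (b), (c) and the Markov property, we may assume that $u_0$ lies in a bounded set $\cK\subset\cC^{-1/2-\kappa/2}$. Let $B$ contain the ball of radius $2\eta$ around an element $f$ of mean $m$. Since $\cK$ is relatively compact in $\cB$, we can choose a mean zero trigonometric polynomial $h$, from a fixed finite family, such that $\|u_0+h-f\|<\eta$. Add the drift $(\partial_s+\lambda)(sh/t)$ to \eqref{scheme} for $0\le s\le t$. This adds $sh/t$ to $z_s$, and hence $O(t^{\theta-\delta/4})$ to $\tn{z,z}_t$. By Lemma \ref{lem fixed}, the new solution satisfies
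\[u_t-u_0-h=(Z_t-Z_0)-(Y_t-Y_0)+(P_t-1)v_0+O(t^{1/25})\quad\text{in }\cB .\]
For a small fixed $t$, the right-hand side has norm less than $\eta$ with probability at least $1/2$. The added drift is deterministic and involves finitely many modes, on which $\lambda q$ is bounded below. Its Girsanov density has a bounded second moment, and the Cauchy--Schwarz inequality gives (d). \qed

\section{Comparison of Dirichlet forms}\label{sec compare}

From now on we replace $\hat J(\eps k)$ by
\[K(k)=\hat J(\eps k)\chi(k/\Lambda)\]
in the definitions of $H_n$ and $X^n$. This multiplies $\mu_n$ and the rates by $1+O(n^{-\infty})$, and changes $X^n$ by $O(n^{-\infty})$ in $L^\infty$. The two dynamics can be coupled so as to agree on $[0,T]$ with probability $1-O(n^{-\infty})$. Thus the replacement affects neither Proposition \ref{prop static} nor Proposition \ref{prop annealed} below, from which the main results follow.

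\subsection{The auxiliary field}
Let $\cV_n$ be the space of real trigonometric polynomials with frequencies in $\{k\ne0:K(k)>0\}$, with the scalar product of $L^2(\T)$. Let $\sigma$ have law $\mu_n$, and let $g$ be an independent centered Gaussian vector in $\cV_n$ with covariance $\beta\eps^2K$. Put
\[u=\beta X^n(\sigma)+g\in\beta m_n+\cV_n,\qquad\varphi_x=\eps u(x/n).\]
Since $-H_n=\br{X^n,K^{-1}X^n}/(2\eps^2)$, the terms quadratic in $\sigma$ cancel, and the joint density of $(\sigma,u)$ is proportional to
\[\exp\Big\{-\frac{\br{u,K^{-1}u}}{2\beta\eps^2}+\sum_x\varphi_x\sigma_x\Big\}.\]
Given $u$, the spins therefore have law $\nu_\varphi$. The law of $u$ is $\pi_n(du)\propto e^{-V(u)}du$, where
\[V(u)=\frac{\br{u,K^{-1}u}}{2\beta\eps^2}-\log\sum_{\sigma\in\Omega_n}\exp\sum_x\varphi_x\sigma_x .\]

For $u\in D_R$, Bernstein's inequality gives $\|u\|_\infty\lesssim\eps^{-1/2-2\kappa}$ and $\|\nabla u\|_\infty\lesssim\eps^{-3/2-3\kappa}$. The average of $\varphi$ is $\beta\eps m_n$, and $\beta-1=O(\eps)$. Expanding $\tanh$ in the equation for $a$ in Subsection \ref{subsec bern}, and using $n^{-1}=\eps^{4/3}$, we obtain
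\begin{equation}\label{small}
|a|\lesssim\eps^{3/2-6\kappa},\qquad|\varphi_x|+|\rho_x|\lesssim\eps^{1/2-2\kappa},\qquad|\partial_b\rho|\lesssim\eps^{5/6-3\kappa}\qquad(u\in D_R).
\end{equation}

\subsection{Two diffusions}
For $k\ne0$, define
\[q=\tilde q=\frac{\beta\eps^2K}{1-K},\qquad\lambda^+=|k|^4,\qquad\lambda^-=|k|^4(1+\eps|k|^2)^{-10\kappa},\qquad M^\pm=\lambda^\pm q .\]
Both $(\lambda^\pm,q,q)$ are schemes. The mobilities $M^\pm$ satisfy, uniformly in $k$,
\begin{equation}\label{mobility}
M^+\ge\beta|k|^2K^2,\qquad M^-\le(1+o(1))|k|^2,\qquad M^-\lesssim\eps^{-2+10\kappa}.
\end{equation}
The first bound follows from $1-K\le\eps^2|k|^2$. For the second, note that $|k|^2q=1+o(1)$ if $|k|\le\eps^{-3/4}$. For larger $k$, $|k|^2q$ is bounded and $(1+\eps|k|^2)^{-10\kappa}=o(1)$. The third bound follows from the rapid decay of $\hat J$.

Let $D$ denote the gradient in $\cV_n$. The diffusions
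\begin{equation}\label{diffusion}
du=-M^\pm DV(u)\,dt+\sqrt{2M^\pm}\,dW
\end{equation}
on $\beta m_n+\cV_n$ have Lipschitz coefficients and are reversible with respect to $\pi_n$. The next lemma is a Taylor expansion, carried out in Appendix \ref{subsec taylor}. It is the only place where the exact value of $\beta$ matters.

\begin{lemma}\label{lem taylor}
For both signs, \eqref{diffusion} is of the form \eqref{scheme} with a negligible remainder.
\end{lemma}

\subsection{Static estimates}
Fix $R_0$ such that $D_{R_0}$ is admissible. Let $\bar\mu_n$, $\bar\pi_n$ and $\bar\P_n$ be the laws of $\sigma$, $u$ and $(\sigma,u)$, each divided by $\pi_n(D_{R_0})$.

\begin{lemma}\label{lem static}
For every admissible $B$, the masses $\bar\pi_n(B)$ and $\bar\mu_n(X^n\in B)$ are bounded away from $0$ and $\infty$ for large $n$. The restrictions of $\bar\pi_n$ to any $D_R$ are tight in $\cB$. For all $R,\eta>0$,
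\begin{equation}\label{close}
\P(\|g\|>\eta)+\bar\P_n\big(\min(\|X^n\|,\|u\|)<R,\ \|X^n-u\|>\eta\big)=O(n^{-\infty}).
\end{equation}
\end{lemma}

\begin{proof}
By stationarity and Proposition \ref{prop langevin}(d), $\pi_n(B)\ge c\,\pi_n(D_R)$ for every admissible $B$ and every $R$. This proves the claim on $\bar\pi_n(B)$.

Given $R$, take $t,R'$ from part (b) of that proposition, and then $\cK$ from part (c), applied to $R',t,\eta$. By reversibility,
\[\tfrac34\pi_n(D_R\setminus\cK)\le\P_{\pi_n}(u_0\notin\cK,\ \tau_{R'}>t)=\P_{\pi_n}(u_t\notin\cK,\ \tau_{R'}>t)\le\eta\,\pi_n(D_{R'}).\]
Since $\cK$ is relatively compact in $\cB$, tightness follows.

The variance of $\Delta_jg(y)$ is at most a constant times
\begin{equation}\label{variance}
\eps^2\min(2^j,\eps^{-1})^3\le\eps^{2\kappa}2^{(1+2\kappa)j}.
\end{equation}
A union bound over $j$ and over a grid of polynomial size gives $\P(\|g\|>\eta)=O(n^{-\infty})$. Since $g$ is independent of $\sigma$, we get $\bar\mu_n(\|X^n\|<R)\le2\bar\pi_n(D_{R+1})\lesssim1$. It follows that, for every $R'$,
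\[\bar\P_n(\|X^n\|<R',\ \|X^n-u\|>\eta)=O(n^{-\infty}).\]

Now fix $u\in D_R$. Under the product measure with means $\rho_x$, the mean of $X^n$ is $Ku+o(1)$ in $L^\infty$, by \eqref{small}. It is therefore bounded in $\cB$. By Hoeffding's inequality, the fluctuations of $\Delta_jX^n(y)$ are sub-Gaussian, with variance bounded as in \eqref{variance}. Conditioning on $\Omega_n$ costs a factor $O(n^{3/2})$. Hence $\nu_\varphi(\|X^n\|\ge R')=O(n^{-\infty})$ for some $R'=R'(R)$. This completes the proof of \eqref{close}. Applying \eqref{close} to a small ball inside $B$ gives the lower bound on $\bar\mu_n(X^n\in B)$.
\end{proof}

Proposition \ref{prop static} follows from Lemma \ref{lem static}. We turn to the Dirichlet forms
\[\cE_n(G)=\frac{n^2}{2\eps^2}\sum_b\int c_b(\nabla_bG)^2d\bar\mu_n,\qquad\cE_n^\pm(F)=\int\br{DF,M^\pm DF}\,d\bar\pi_n .\]

\subsection{From the spins to the field}

\begin{lemma}\label{lem lower}
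Let $G:\Omega_n\to\R$ and $F(u)=E_\varphi[G]$. For every $R$, uniformly in $G$,
\[\int_{D_R}\br{DF,M^-DF}\,d\bar\pi_n\le(1+o(1))\,\cE_n(G).\]
\end{lemma}

\begin{proof}
Fix $u\in D_R$ and write $\mathcal D=\mathcal D_\varphi(G)$. For $S\subset\T_n$, put $\alpha(S)=\operatorname{Cov}_\varphi(G,\omega_S)$, and let $\alpha_1(x)=\alpha(\{x\})$. By Lemma \ref{lem bern}(iii) and (i),
\begin{equation}\label{absorb}
\sum_{|S|\le3}\alpha(S)^2\lesssim\operatorname{Var}_\varphi(G)\lesssim n^2\mathcal D .
\end{equation}
We claim that
\begin{equation}\label{claim}
\sum_b(\partial_b\alpha_1)^2\le\big(\tfrac12+o(1)\big)\mathcal D .
\end{equation}

We start from the integration by parts formula of \cite{JM}. For $b=\{x,y\}$,
\[\omega_x-\omega_y=j_b-(\partial_b\rho)\,\omega_x\omega_y,\qquad j_b=\frac{\sigma_x-\sigma_y}{(1+\sigma_x\rho_x)(1+\sigma_y\rho_y)} .\]
The product $j_b(\sigma)\nu_\varphi(\sigma)$ changes sign under $\sigma\mapsto\sigma^b$. Hence, if $S\cap b=\emptyset$,
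\begin{equation}\label{ibp}
\alpha(S\cup\{x\})-\alpha(S\cup\{y\})=d(S,b)-(\partial_b\rho)\,\alpha(S\cup b),\qquad d(S,b)=-\tfrac12E_\varphi[\omega_S\,j_b\nabla_bG].
\end{equation}
Lemma \ref{lem bern}(ii) and \eqref{small} give $E_\varphi[j_b^2]=2+o(1)$. By the Cauchy--Schwarz inequality, and by Lemma \ref{lem bern}(iii) applied to $j_b\nabla_bG$,
\begin{equation}\label{dbound}
\sum_bd(\emptyset,b)^2\le\big(\tfrac12+o(1)\big)\mathcal D,\qquad\sum_b\sum_{z\notin b}d(\{z\},b)^2\lesssim\mathcal D .
\end{equation}

Let $\varrho=\max_b|\partial_b\rho|$. By \eqref{ibp} with $S=\emptyset$, the claim reduces to $\varrho^2\sum_b\alpha(b)^2=o(1)\mathcal D$. The bound \eqref{absorb} alone does not give this, because $\varrho^2n^2$ may be large. We first move one end of the bond along the flow. Apply Lemma \ref{lem flow} to $f(z)=\alpha(\{x,z\})$, and express $\partial_bf$ by \eqref{ibp} with $S=\{x\}$. Summing over $x$ and $i$, we get
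\[\sum_b\alpha(b)^2\lesssim\sum_x\sum_{b\not\ni x}d(\{x\},b)^2+\varrho^2\sum_{|S|=3}\alpha(S)^2+n^{-3}\sum_{|S|=2}\alpha(S)^2\lesssim(1+\varrho^2n^2)\mathcal D ,\]
where we used \eqref{dbound} and \eqref{absorb}. By \eqref{small}, $\varrho^2(1+\varrho^2n^2)\lesssim\eps^{2/3-12\kappa}$. This proves \eqref{claim}.

We have $\operatorname{Cov}_\varphi(G,\sigma_x)=(1-\rho_x^2)\alpha_1(x)$. Therefore $DF=\iota(\alpha_1)-\iota(\rho^2\alpha_1)$, where $\iota(f)$ is the projection of $\eps\sum_xf(x)\delta_{x/n}$ on $\cV_n$. Since $\Lambda=o(n)$, the symbol of the rescaled lattice Laplacian is $-(1+o(1))|k|^2$ on $\cV_n$. The discrete Parseval identity, the relation $\eps^2n^3=\eps^{-2}$ and \eqref{mobility} now give
\[\br{\iota(\alpha_1),M^-\iota(\alpha_1)}\le(1+o(1))\frac{n^2}{\eps^2}\sum_b(\partial_b\alpha_1)^2\le(1+o(1))\frac{n^2}{2\eps^2}\mathcal D .\]
Similarly, by \eqref{small} and \eqref{absorb},
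\[\br{\iota(\rho^2\alpha_1),M^-\iota(\rho^2\alpha_1)}\lesssim\eps^{-2+10\kappa}\,\eps^{-2}\,\eps^{2-8\kappa}\sum_x\alpha_1(x)^2\lesssim\eps^{2\kappa}\frac{n^2}{\eps^2}\mathcal D .\]
This last bound is the reason for lowering the mobility at high frequencies. We conclude by integrating over $u\in D_R$ and recalling that $c_b=1+o(1)$.
\end{proof}

\subsection{From the field to the spins}

\begin{lemma}\label{lem upper}
Let $F$ be a function of class $H^1$ on $\beta m_n+\cV_n$ which vanishes outside $D_R$, and let $G(\sigma)=\E[F(u)\mid\sigma]$. Uniformly in $F$,
\[\frac{n^2}{2\eps^2}\sum_b\int_{\{X^n\in D_R\}}c_b(\nabla_bG)^2d\bar\mu_n\le(1+o(1))\,\cE_n^+(F).\]
\end{lemma}

\begin{proof}
Let $X^n(\sigma)\in D_R$ and $b=\{x,y\}$. The exchange across $b$ shifts $\beta X^n$ by $(\sigma_y-\sigma_x)h_b$, where $h_b=\beta\eps^3K(\delta_{x/n}-\delta_{y/n})\in\cV_n$. By Jensen's inequality,
\[(\nabla_bG)^2\le(\sigma_x-\sigma_y)^2\int_0^1\E\Big[\big\langle DF\big(u+s(\sigma_y-\sigma_x)h_b\big),h_b\big\rangle^2\,\Big|\,\sigma\Big]ds .\]
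By the Cameron--Martin formula, the shift can be removed at the cost of a density bounded by $\exp\{2\eps|g(x/n)-g(y/n)|\}$. Where $DF(u)\ne0$, the norm of $g=u-\beta X^n$ in $\cB$ is bounded. So $\eps\|g\|_\infty=o(1)$ there, and the density is at most $1+o(1)$.

We now integrate over $\sigma$ and condition on $u$. By Lemma \ref{lem bern}(ii), $E_\varphi[(\sigma_x-\sigma_y)^2]=2+o(1)$ on $D_R$. The left-hand side in the lemma is therefore at most
\[(1+o(1))\frac{n^2}{\eps^2}\int\sum_b\br{DF,h_b}^2d\bar\pi_n\le(1+o(1))\beta^2\int\br{DF,|k|^2K^2DF}\,d\bar\pi_n ,\]
by the discrete Parseval identity. The first bound in \eqref{mobility} finishes the proof.
\end{proof}

\section{Proof of the main results}\label{sec proof}

The main results follow from an averaged statement.

\begin{proposition}\label{prop annealed}
Let $B$ be admissible, and let $\nu_n\le C\mu_n^B$ be probability measures under which $X^n$ converges in law in $\cB$ to $\nu$. Then $\E^n_{\nu_n}[\Psi(X^n_\cdot)]\to\E_\nu[\Psi(X_\cdot)]$ for every test functional $\Psi$.
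\end{proposition}

It suffices to prove this along a subsequence of any given subsequence. By Lemma \ref{lem static}, we may assume that there is a measure $\pi$ on $\cB$, finite on bounded sets, such that
\[\int f\,d\bar\pi_n\to\int f\,d\pi,\qquad\int f(X^n)\,d\bar\mu_n\to\int f\,d\pi\]
for all bounded continuous $f$ with bounded support. Moreover, $\nu_n\lesssim\bar\mu_n$ and $\nu\lesssim\pi$.

Call $R$ \emph{regular} if $\pi(\partial D_R)=0$ and, for $\pi$-almost every starting point, the map $R'\mapsto\tau_{R'}(X)$ is almost surely continuous at $R$. This map is monotone, so all but countably many $R$ are regular.

\subsection{Resolvents}
Let $Q^n_t$ and $Q_t$ be the semigroups of $\sigma(t)$ and $X$, killed when the field leaves $D_R$. For a bounded Lipschitz function $f$ on $\cB$, we also write $f$ for $f(X^n)$. Fix $\alpha>0$ and put
\[\cR_n(R)=\int_0^\infty e^{-\alpha t}\br{f,Q^n_tf}_{\bar\mu_n}dt,\qquad\cR(R)=\int_0^\infty e^{-\alpha t}\br{f,Q_tf}_\pi\,dt .\]

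\begin{lemma}\label{lem resolvent}
If $R$ is regular, then $\cR_n(R)\to\cR(R)$.
\end{lemma}

\begin{proof}
Define $\cR_n^\pm(R)$ in the same way for the diffusions \eqref{diffusion} and the measure $\bar\pi_n$. By Proposition \ref{prop langevin}(a) and Lemma \ref{lem taylor},
\begin{equation}\label{both}
\cR_n^\pm(R')\to\cR(R')\qquad\text{for every regular }R'.
\end{equation}
Since $\cR$ is continuous at $R$, it suffices to prove that, for small $\eta>0$,
\begin{equation}\label{sandwich}
\cR_n^+(R-\eta)-o(1)\le\cR_n(R)\le\cR_n^-(R+\eta)+o(1).
\end{equation}
By reversibility,
\[\cR_n(R)=\sup\Big\{\int(2fG-\alpha G^2)\,d\bar\mu_n-\cE_n(G):\ G=0\text{ outside }\{X^n\in D_R\}\Big\}.\]
The same formula holds for $\cR^\pm_n(R)$, with $\bar\pi_n$, $\cE_n^\pm$ and functions $F\in H^1_0(D_R\cap(\beta m_n+\cV_n))$. The maximizers are the killed resolvents of $f$. They are bounded by $\sup|f|/\alpha$, and their energies are bounded by Lemma \ref{lem static}.

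Let $G$ be the maximizer for $\cR_n(R)$. Take $F(u)=\vartheta(\|u\|)E_\varphi[G]$, where $0\le\vartheta\le1$ is Lipschitz, equals one on $[0,R+\eta/2]$ and vanishes on $[R+\eta,\infty)$. By Jensen's inequality, $\int F^2d\bar\pi_n\le\int G^2d\bar\mu_n$. By \eqref{close}, $\int fF\,d\bar\pi_n=\int fG\,d\bar\mu_n+o(1)$. The gradient of $\vartheta(\|u\|)$ is bounded by a power of $n$, and on its support $E_\varphi[G]^2$ has integral $O(n^{-\infty})$, again by \eqref{close}. Lemma \ref{lem lower} thus gives $\cE_n^-(F)\le\cE_n(G)+o(1)$. This proves the second inequality in \eqref{sandwich}.

Conversely, let $F$ be the maximizer for $\cR_n^+(R-\eta)$, and take $G=\mathbf 1\{X^n\in D_R\}\,\E[F\mid\sigma]$. As before, $\int G^2d\bar\mu_n\le\int F^2d\bar\pi_n$ and $\int fG\,d\bar\mu_n=\int fF\,d\bar\pi_n+o(1)$. One exchange changes $X^n$ by $O(\gamma)$ in $L^\infty$. So if an exchange leads from $\sigma$ out of $\{X^n\in D_R\}$, then
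\[|G(\sigma)|\lesssim\P(\|g\|>\eta/2)=O(n^{-\infty}).\]
These exchanges and their reversals contribute $O(n^{-\infty})$ to $\cE_n(G)$. Lemma \ref{lem upper} bounds the others, and gives $\cE_n(G)\le\cE^+_n(F)+o(1)$. This proves the first inequality.
\end{proof}

\subsection{Finite-dimensional distributions}
Fix a regular $R$. In this subsection, norms and scalar products are those of $L^2(\bar\mu_n)$ and $L^2(\pi)$, restricted to $D_R$. The convergence \eqref{both} also holds for two different functions $f,h$, so $Q_t$ is symmetric with respect to $\pi$. It is therefore a contraction semigroup, and it is strongly continuous because $X$ has continuous paths.

The functions $t\mapsto\br{f,Q^n_tf}$ are bounded and nonincreasing. By Lemma \ref{lem resolvent}, their Laplace transforms converge to that of the continuous function $\br{f,Q_tf}$. Hence they converge pointwise. By polarization and the identity $\|Q^n_tf\|_{L^2}^2=\br{f,Q^n_{2t}f}$,
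\begin{equation}\label{strong}
\|Q^n_tf-h\|_{L^2}\to\|Q_tf-h\|_{L^2}\qquad\text{for all bounded Lipschitz }f,h .
\end{equation}

Write $G_n\Rightarrow G$ if, for every $\eta>0$, there is a bounded Lipschitz $h$ with $\|G-h\|_{L^2}<\eta$ and $\limsup_n\|G_n-h\|_{L^2}<\eta$. This relation is preserved under multiplication by a bounded Lipschitz function. By \eqref{strong} and contractivity, it implies $Q^n_tG_n\Rightarrow Q_tG$. Since $\nu_n\lesssim\bar\mu_n$ and $\nu\lesssim\pi$, it also implies $\int G_n\,d\nu_n\to\int G\,d\nu$. By the Markov property and induction, we conclude that
\begin{equation}\label{fdd}
\E^n_{\nu_n}\Big[\prod_if_i(X^n_{t_i});\ \tau_R>T\Big]\to\E_\nu\Big[\prod_if_i(X_{t_i});\ \tau_R>T\Big]
\end{equation}
for any finite family of times $t_i\in[0,T]$ and bounded Lipschitz functions $f_i$.

\subsection{Tightness}
We use the forward-backward decomposition of Lyons and Zheng \cite{LZ}. For a trigonometric polynomial $h$, let $N$ be the Dynkin martingale of $\br{X^n_t,h}$. Its jumps are $O(\eps^3/n)$, and its bracket grows at a rate $O(n^2\eps^{-2}\cdot n^3\cdot\eps^6n^{-2})=O(1)$. Hence $N$ is tight with continuous limit points, uniformly in the initial configuration.

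The path measure started from $\bar\mu_n$ and restricted to $\{\tau_R>T\}$ has bounded mass, and is invariant under time reversal on $[0,T]$. Let $\hat N$ be the same functional as $N$, evaluated on the reversed path. Up to the convention at jump times,
\[2\br{X^n_t-X^n_s,h}=(N_t-N_s)-(\hat N_{T-s}-\hat N_{T-t}).\]
So $\br{X^n_\cdot,h}$ is tight under this measure, with continuous limit points. The same holds under $\nu_n$ on $\{\tau_R>T\}$. On this event the path stays in $D_R$, which is relatively compact in $\cC^{-1}$. Thus the restricted laws of $X^n_\cdot$ are tight in $D([0,T],\cC^{-1})$.

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop annealed}]
By \eqref{fdd} and tightness, $\E^n_{\nu_n}[\Psi_0;\tau_R>T]\to\E_\nu[\Psi_0;\tau_R>T]$ for every regular $R$. The event $\{\tau_R>T\}$ equals $\{\sup_{t\le T}\|X_t\|<R\}$. If $\psi$ is of class $C^1$, we conclude by integrating against $-\psi'(R)\,dR$. The general case follows by uniform approximation.
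\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Suppose that the statement fails. After changing the sign of $\Psi$ if necessary, there are $\eta>0$ and a subsequence along which
\[\E^n_\sigma[\Psi]-\E_{X^n(\sigma)}[\Psi]>\eta\]
on a set of $\mu_n^B$-measure at least $\eta$. Let $\nu_n$ be $\mu_n^B$ conditioned on this set. By Proposition \ref{prop static}, the law of $X^n$ under $\nu_n$ converges to some $\nu$ along a further subsequence. The map $X_0\mapsto\E_{X_0}[\Psi]$ is bounded and continuous by Proposition \ref{prop langevin}(a). Together with Proposition \ref{prop annealed}, this shows that the $\nu_n$-averages of both terms converge to $\E_\nu[\Psi]$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor main}]
Convergence against all test functionals is determined by a countable family $\Psi_i$ with $|\Psi_i|\le1$. Let
\[d_n(\sigma)=\sum_i2^{-i}\big|\E^n_\sigma[\Psi_i]-\E_{X_0}[\Psi_i]\big|,\]
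and let $B(\eta)$ be the ball of radius $\eta$ around $X_0$. By Theorem \ref{thm main} and continuity in the initial datum, $\lim_{\eta\to0}\limsup_n\int d_n\,d\mu_n^{B(\eta)}=0$. We choose the radii by a diagonal argument and apply Markov's inequality.
\end{proof}

\appendix

\section{Calculations}\label{sec calc}

\subsection{Proof of Lemma \ref{lem gauss}}\label{subsec gauss}
We follow the method of \cite{MWX}, using space-time Fourier variables. Write $\br k=1+|k|$. We use the bound
\begin{equation}\label{conv}
\sum_{k_1+k_2=k}\br{k_1}^{-a_1}\br{k_2}^{-a_2}\lesssim\br k^{3-a_1-a_2}\qquad(a_1,a_2<3<a_1+a_2).
\end{equation}
In a resonant product the sum is restricted to $\br{k_1}\asymp\br{k_2}\gtrsim\br k$, and then only $a_1+a_2>3$ is needed.

In terms of the space-time Fourier transform $\hat W$ of the noise,
\[\hat Z_t(k)=\int_\R e^{ipt}\frac{\sqrt{2\lambda(k)q(k)}}{ip+\lambda(k)}\,\hat W(dp,k).\]
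The spectral measure of $\hat Z(k)$ is $q(k)$ times the Cauchy law of scale $\lambda(k)$. The operator $\bar I$ has symbol
\[\mathfrak g(p,k)=\frac{\lambda(k)\tilde q(k)}{ip+\lambda(k)},\qquad|\mathfrak g|\le\tilde q\lesssim\br k^{-2}.\]

Expand each term of the data into Wiener chaoses. A component is an integral of Wick products of modes $(p_i,k_i)$ of $Z$, called leaves, against a kernel $\mathfrak h$. The variance of its $k$-th Fourier coefficient is at most a constant times
\[\mathfrak S(k)=\sum_{\sum k_i=k}\ \prod_iq(k_i)\ \big(\mathbf E|\mathfrak h|^4\big)^{1/2},\]
where $\mathbf E$ averages over independent Cauchy variables $p_i$ of scales $\lambda(k_i)$. We shall show that
\begin{equation}\label{goal}
\mathfrak S(k)\lesssim\br k^{-3-2a+\eta}\qquad\text{for every small }\eta>0 .
\end{equation}

The convergence conditions for all sums below are strict inequalities. So \eqref{goal} survives, with $2\eta$ in place of $\eta$, the insertion of a factor $\prod\br{k_i}^{4\eta'}$ with $\eta'\ll\eta$. This has two consequences. First, a time increment multiplies $|\mathfrak h|^2$ by at most $4|t-s|^{\eta'}|\sum p_i|^{\eta'}$. By the Cauchy--Schwarz inequality and $\lambda\lesssim|k|^4$, its variance is $O(|t-s|^{\eta'}\br k^{-3-2a+2\eta})$. Second, the sums over the leaves converge uniformly in $n$. For fixed $k_i$ the chaos integrands converge in $L^2$, by dominated convergence, to limits independent of the scheme. Gaussian hypercontractivity, Besov embedding and Kolmogorov's criterion then give the stated convergence.

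\emph{Components without contractions.} For $Z$, $Z^{(2)}$ and $U$, \eqref{conv} gives $\mathfrak S\lesssim\br k^{-2}$, $\br k^{-1}$ and $\br k^{-5}$. For $Y$, the sum $p=p_1+p_2+p_3$ is Cauchy of scale $\sum\lambda(k_i)\gtrsim\prod\br{k_i}$. Therefore
\[\big(\mathbf E|\mathfrak g(p,k)|^4\big)^{1/2}\le\tilde q(k)^2\Big(\frac{\lambda(k)}{\lambda(k)+\sum\lambda(k_i)}\Big)^{1/2}\lesssim\br k^{-4+4\eta}\prod_i\br{k_i}^{-\eta},\]
and \eqref{conv} gives $\mathfrak S\lesssim\br k^{-4+\eta}$. Since $|p|^{1/10}|\mathfrak g|^2\le\lambda^{1/10}\tilde q|\mathfrak g|$, the same computation bounds the variance of $\hat Y_t(k)-\hat Y_s(k)$ by $C|t-s|^{1/10}\br k^{-7/2}$. This yields the assertion in $C^\delta([0,T],L^\infty)$. For the highest chaoses of $\Theta_1,\Theta_2,\Theta_3$, the resonant form of \eqref{conv} gives $\br k^{-3+\eta}$, $\br k^{-3}$ and $\br k^{-2+\eta}$.

\emph{Components with one contraction.} Let $l$ be the frequency passing through $\bar I$, and let $l'$ be the total frequency of the leaves under $\bar I$. Resonance forces $\br l\gtrsim\br k$, so
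\[|\mathfrak h|\lesssim\sum_{\br l\gtrsim\br k}\br l^{-2}\br{l-l'}^{-2}\lesssim(\br k+\br{l'})^{-1}.\]
For $\Theta_1$ and $\Theta_2$ two leaves remain, and $\mathfrak S\lesssim\br k^{-2}\br k^{-1}$. For $\Theta_3$ there are two leaves under $\bar I$ and one outside. Using $|\mathfrak h|^2\lesssim\br k^{-1}\br{l'}^{-1}$, we get
\[\mathfrak S(k)\lesssim\br k^{-1}\sum_{l'}\br{l'}^{-2}\br{k-l'}^{-2}\lesssim\br k^{-2}.\]

\emph{Components with two contractions.} For $U\circ Z^{(2)}$ this component is the constant $\sfb$, which has been subtracted. For $\Theta_3$ one leaf $(p,k)$ remains, and $\mathfrak h=\sfb(p,k)-\sfb(0,0)$, where $\sfb(0,0)=\sfb$ and
\[\sfb(p,k)=2\sum_{l_1,l_2}q(l_1)q(l_2)\frac{\operatorname{res}(k+l,-l)\,(\lambda\tilde q)(k+l)}{ip+\lambda(k+l)+\lambda(l_1)+\lambda(l_2)},\qquad l=l_1+l_2 .\]
Here $\operatorname{res}$ is the symbol of the resonant product. It is smooth of order zero, and $\operatorname{res}(l,-l)=1$. Consider the shell $\max(|l_1|,|l_2|)\in[N,2N)$, with $N$ dyadic. Its contribution to $\sfb(p,k)$ is $O(1)$. If $N\gg\br k$, the terms with $|l|\le(N\br k)^{1/2}$ contribute $O((\br k/N)^{1/2})$ to both sums. By \eqref{symbol}, each of the other terms changes by $O(|k|/|l|+|p|/N^3)\,q(l_1)q(l_2)\br l^{-2}$ when $(p,k)$ is replaced by $(0,0)$. Hence
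\[|\mathfrak h|\lesssim\sum_N\min\big\{1,(\br k/N)^{1/2}+|p|/N^3\big\}\lesssim\log(2+|k|+|p|),\]
and the series converges uniformly in $n$. Thus $\mathfrak S\lesssim\br k^{-2+\eta}$, and \eqref{goal} is proved.

\emph{Higher Wick powers.} Since $q$ is supported in $\{|k|\le2\Lambda\}$, all frequencies are $O(\Lambda)$. We use $\br l^{-1}\lesssim\Lambda\br l^{-2}$ and \eqref{conv} inductively to get $\mathfrak S(k)\lesssim\Lambda^{i-2}\br k^{-1}$ for $Z^{(i)}$. Time increments cost an arbitrarily small power of $\Lambda$. This gives the last assertion. \qed

\subsection{Proof of Lemma \ref{lem taylor}}\label{subsec taylor}
Since $K^{-1}/(\beta\eps^2)=q^{-1}+1/(\beta\eps^2)$ on $\cV_n$, the drift in \eqref{diffusion} is $-\lambda^\pm(u+q\mathcal N)$, where
\[\mathcal N=\frac u{\beta\eps^2}-\frac1{\eps^3n^3}\sum_xE_\varphi[\sigma_x]\,\delta_{x/n}.\]
Only the frequencies $0<|k|\le2\Lambda$ of $\mathcal N$ matter, so constants may be dropped. Let $u\in D_R$ and $\bar a=a/\eps=O(\eps^{1/2-6\kappa})$. By Lemma \ref{lem bern}(ii),
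\[\eps^{-3}E_\varphi[\sigma_x]=\eps^{-3}\tanh\big(\eps(u(x/n)+\bar a)\big)+O(\eps).\]
We expand $\tanh$ to fifth order. The terms $\eps^4u^7$, $\bar a^2u$ and $\eps^2\bar au^4$ are $O(\eps^{1/2-14\kappa})$. Since $\Lambda=o(n)$, sampling a polynomial of degree five in $u$ on the grid does not change the relevant frequencies. A bounded function on the grid, after applying $\chi(k/2\Lambda)$, gives a bounded function on $\T$. We may therefore take
\[\mathcal N=\frac{\beta^{-1}-1}{\eps^2}u+\frac13u^3-\frac2{15}\eps^2u^5+\bar a\,\mathsf H_2(u)+O(\eps^{1/3}),\]
with the error measured in $L^\infty$.

Now insert $u^3=\mathsf H_3(u)+3\sfc u$ and $u^5=\mathsf H_5(u)+10\sfc\,\mathsf H_3(u)+15\sfc^2u$. The coefficient of $u$ becomes $\eps^{-2}(\beta^{-1}-1)+\sfc-2\eps^2\sfc^2$. By \eqref{beta}, and since $\sfc=\beta\mathfrak c_n+O(n^{-\infty})$,
\[\frac{\beta^{-1}-1}{\eps^2}=-(\mathfrak c_n-\mathfrak b_n+A)+\eps^2\mathfrak c_n^2+o(1),\qquad\sfc=\mathfrak c_n+\eps^2\mathfrak c_n^2+o(1).\]
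So the coefficient equals $\mathfrak b_n-A+o(1)$. Because $\tilde q=q$, we can symmetrize the sum in \eqref{constants} over $(l_1,l_2,-l_1-l_2)$. This removes $\lambda$, and shows that $\sfb=\beta^3\mathfrak b_n+O(n^{-\infty})=\mathfrak b_n+o(1)$ for both signs. Thus $\mathcal N=\frac13\mathsf H_3(u)+(\sfb-A)u+r(u)$, as required in \eqref{scheme}, with
\[r(u)=\sum_{i\in\{2,3,5\}}r_i\,\eps^{(i-1)/2}\mathsf H_i(u)+o(1)u+O(\eps^{1/3})\]
and scalars $r_i=O(\eps^{-6\kappa})$.

It remains to check \eqref{negligible}. The following bounds hold uniformly in $t\le T$, with constants bounded in probability. By Lemma \ref{lem gauss} and Bernstein's inequality, $\|Z\|_\infty\lesssim\eps^{-1/2-2\kappa}$ and
\[\eps^{i/2}\|Z^{(i)}\|_{-s}\lesssim\eps^{s-5\kappa}.\]
The latter holds for $0<s\le1$ if $2\le i\le5$, and for $0<s\le1/2$ if $i=1$. With $w=u-Z$, Taylor's formula gives
\[\mathsf H_i(u)=Z^{(i)}+iZ^{(i-1)}w+O\big(\eps^{-(i-2)(1/2+2\kappa)}\|w\|_\infty^2\big).\]
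We take $s=1/2+\delta$ in the first term and $s=\delta/2$ in the second, and obtain
\[\eps^{(i-1)/2}\|\mathsf H_i(u)\|_{-1/2-\delta}\lesssim\eps^{\delta-5\kappa}+\eps^{\delta/2-5\kappa}\|w\|_\delta+\eps^{1/2-6\kappa}\|w\|_\delta^2 .\]
Since $\delta/2>11\kappa$, the remainder is negligible. \qed

\begin{thebibliography}{99}

\bibitem{BCD} H.~Bahouri, J.-Y. Chemin and R.~Danchin. \emph{Fourier analysis and nonlinear partial differential equations}. Springer, 2011.

\bibitem{BB} R.~Bauerschmidt and T.~Bodineau. A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.} 276, 2019.

\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. Kawasaki dynamics beyond the uniqueness threshold. \emph{Probab. Theory Related Fields}, 2025.

\bibitem{BPRS} L.~Bertini, E.~Presutti, B.~R\"udiger and E.~Saada. Dynamical fluctuations at the critical point: convergence to a nonlinear stochastic PDE. \emph{Theory Probab. Appl.} 38, 1993.

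\bibitem{Caputo} P.~Caputo. Spectral gap inequalities in product spaces with conservation laws. In \emph{Stochastic analysis on large scale interacting systems}, Adv. Stud. Pure Math. 39, 2004.

\bibitem{CC} R.~Catellier and K.~Chouk. Paracontrolled distributions and the 3-dimensional stochastic quantization equation. \emph{Ann. Probab.} 46, 2018.

\bibitem{FR} J.~Fritz and B.~R\"udiger. Time dependent critical fluctuations of a one dimensional local mean field model. \emph{Probab. Theory Related Fields} 103, 1995.

\bibitem{FG} M.~Furlan and M.~Gubinelli. Weak universality for a class of 3d stochastic reaction-diffusion models. \emph{Probab. Theory Related Fields} 173, 2019.

\bibitem{Ghafari} J.~Ghafari. Paracontrolled approach to the stochastic Cahn--Hilliard equation. arXiv:2609.02197, 2026.

\bibitem{GLP} G.~Giacomin, J.~L. Lebowitz and E.~Presutti. Deterministic and stochastic hydrodynamic equations arising from simple microscopic model systems. In \emph{Stochastic partial differential equations: six perspectives}, Math. Surveys Monogr. 64, 1999.

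\bibitem{GMW} P.~Grazieschi, K.~Matetski and H.~Weber. The dynamical Ising--Kac model in 3D converges to $\Phi^4_3$. \emph{Probab. Theory Related Fields} 191:671--778, 2025.

\bibitem{GOVW} N.~Grunewald, F.~Otto, C.~Villani and M.~G. Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45, 2009.

\bibitem{GIP} M.~Gubinelli, P.~Imkeller and N.~Perkowski. Paracontrolled distributions and singular PDEs. \emph{Forum Math. Pi} 3, 2015.

\bibitem{HX} M.~Hairer and W.~Xu. Large-scale behavior of three-dimensional continuous phase coexistence models. \emph{Comm. Pure Appl. Math.} 71, 2018.

\bibitem{Iberti} M.~Iberti. \emph{Ising--Kac models near criticality}. PhD thesis, University of Warwick, 2018.

\bibitem{JM} M.~Jara and O.~Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526, 2018.

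\bibitem{KS} K.~Kuwae and T.~Shioya. Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry. \emph{Comm. Anal. Geom.} 11, 2003.

\bibitem{LZ} T.~J. Lyons and W.~Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} 157--158, 1988.

\bibitem{MW} J.-C. Mourrat and H.~Weber. Convergence of the two-dimensional dynamic Ising--Kac model to $\Phi^4_2$. \emph{Comm. Pure Appl. Math.} 70, 2017.

\bibitem{MW3} J.-C. Mourrat and H.~Weber. The dynamic $\Phi^4_3$ model comes down from infinity. \emph{Comm. Math. Phys.} 356, 2017.

\bibitem{MWX} J.-C. Mourrat, H.~Weber and W.~Xu. Construction of $\Phi^4_3$ diagrams for pedestrians. In \emph{From particle systems to partial differential equations}, Springer, 2017.

\bibitem{Quastel} J.~Quastel. Bulk diffusion in a system with site disorder. \emph{Ann. Probab.} 34, 2006.

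\bibitem{RYZ} M.~R\"ockner, H.~Yang and R.~Zhu. Conservative stochastic two-dimensional Cahn--Hilliard equation. \emph{Ann. Appl. Probab.} 31, 2021.

\bibitem{Wu} Z.~Wu. Fluctuating hydrodynamics of the Ising--Kac--Kawasaki model and nonlinear fluctuations near criticality. arXiv:2511.15263, 2025.

\bibitem{Zhang} Q.~Zhang. Stochastic Cahn--Hilliard equation and $\phi^4_1$ Gibbs measure from one-dimensional Ising--Kac--Kawasaki dynamics. arXiv:2603.29923, 2026.

\bibitem{Zhao} L.~Zhao. Nonequilibrium fluctuations and moderate deviations for the occupation time of the SSEP with Glauber dynamics. arXiv:2604.10509, 2026.

\end{thebibliography}
\end{document}
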